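# Support varieties of reduced enveloping algebras and the Premet–Skryabin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the support variety of every reduced enveloping algebra $U_\chi(\mathfrak g)$ of every finite-dimensional restricted Lie algebra, in every prime characteristic. We prove the 1999 conjecture of Premet and Skryabin that some $U_\chi(\mathfrak g)$ is semisimple only if some linear form on $\mathfrak g$ has a toral stabiliser. For the Lie algebra of an arbitrary linear algebraic group, we show that the support variety is the restricted nullcone of the stabiliser of $\chi$. Premet conjectured this for reductive groups in 1997, and it was open in bad characteristic.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\mathfrak g$ be a restricted Lie algebra of dimension $n$ over $k$. There is no condition on $p$.

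Write $U=U(\mathfrak g)$ and $S=S(\mathfrak g)=k[\mathfrak g^*]$. The central elements $\xi(y)=y^p-y^{[p]}$ generate the $p$-centre $Z_p$. Let $Z$ be the full centre of $U$, and let $Q_p\subset Q$ be the fraction fields of $Z_p\subset Z$. For $\chi\in\mathfrak g^*$ put
$$U_\chi=U_\chi(\mathfrak g)=U/(\xi(y)-\chi(y)^p: y\in\mathfrak g),\qquad \mathfrak g_\chi=\{x\in\mathfrak g:\chi([x,\mathfrak g])=0\}.$$
The centraliser of $x\in\mathfrak g$ is denoted $\mathfrak g^x$. For a restricted subalgebra $\mathfrak h$, put $\mathcal N_p(\mathfrak h)=\{x\in\mathfrak h:x^{[p]}=0\}$.

All $U_\chi$-modules are finite-dimensional. If $x\in\mathcal N_p(\mathfrak g)$, then $(x-\chi(x))^p=0$ in $U_\chi$. The *support variety* $\mathcal V(M)$ of a $U_\chi$-module $M$ consists of $0$ and those $x\in\mathcal N_p(\mathfrak g)$ for which $x-\chi(x)$ has a Jordan block of size less than $p$ on $M$. The support variety of $U_\chi$ is
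$$\mathcal V(\chi)=\bigcup_M\mathcal V(M).$$
It equals $\mathcal V(E)$, where $E$ is the direct sum of the simple $U_\chi$-modules. It is zero exactly when $U_\chi$ is semisimple, and its dimension is the largest complexity of a $U_\chi$-module (see §2).

### Previous results

**Semisimplicity.** Premet and Skryabin proved that if some $\mathfrak g_\chi$ is a torus, then $U_\psi$ is semisimple for generic $\psi$ [PSk, Theorem 4.4]. They conjectured the converse [PSk, 4.4]. Ma and Premet still record it as a conjecture in late 2026 [MP, §1.3]. Even the non-semisimplicity of one particular $U_\eta(W(2))$ was left open in [PSk]. It was established in [MP] by computing the centre of $U(W(2))$.

The recent preprint [A] announces a proof of the first Kac–Weisfeiler conjecture and studies dimensions of simple modules. That conjecture concerns the degree of $Q/Q_p$, whereas the Premet–Skryabin conjecture concerns its separability. I have seen only excerpts of [A], and nothing below depends on it.

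**Support varieties.** For Lie algebras of reductive groups, under mild hypotheses, Premet proved that $\mathcal V(\chi)\subseteq\mathcal N_p(\mathfrak g_\chi)$ and conjectured equality [P1, P3]. He proved equality in good characteristic [P2]. The case of bad characteristic is stated as open in [P3].

### New results

**Theorem A.** *For every restricted Lie algebra $\mathfrak g$,*
$$\min_{\chi}\dim\mathcal V(\chi)\;=\;\min_\chi\dim\mathcal N_p(\mathfrak g_\chi)\;=\;\dim_Q\Omega_{Q/Q_p}.$$
*In particular, the Premet–Skryabin conjecture holds, and the following are equivalent:*

1. *some $U_\chi$ is semisimple;*
2. *some $\mathfrak g_\chi$ is a torus;*
3. *$Q/Q_p$ is separable.*

**Theorem B.** *Let $\mathfrak g=\operatorname{Lie}G$, where $G$ is any smooth affine algebraic group over $k$. Then*
$$\mathcal V(\chi)=\mathcal N_p(\mathfrak g_\chi)\qquad\text{for every }\chi\in\mathfrak g^*.$$
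*Hence $U_\chi$ is semisimple if and only if $\mathfrak g_\chi$ is a torus. More generally, for a restricted subalgebra $\mathfrak h$, all $U_\chi(\mathfrak g)$-modules are projective over $U_\chi(\mathfrak h)$ if and only if $\mathfrak h\cap\mathfrak g_\chi$ is a torus.*

This proves Premet's conjecture in all characteristics and removes the assumption that $G$ is reductive.

For general $\mathfrak g$ both inclusions in Theorem B can fail (§8), but there is still an exact formula. For $0\ne x\in\mathcal N_p(\mathfrak g)$ and $y\in\mathfrak g$, put
$$x_y=\sum_{i=0}^{p-1}\frac{s^i}{i!}(\operatorname{ad}y)^i(x)\in\mathfrak g[s],\qquad \beta_x(y)=\text{the coefficient of }s^p\text{ in }(x_y)^{[p]}.$$
Also put
$$\mathfrak c_x=\{u\in\mathfrak g^x:[u,\mathfrak g^x]\subseteq[x,\mathfrak g]\},\qquad \Sigma_x=\{\chi\in\mathfrak g^*:x\in\mathcal V(\chi)\}.$$
The set $\Sigma_x$ is to be compared with $[x,\mathfrak g]^\perp=\{\chi:x\in\mathfrak g_\chi\}$.

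**Theorem C.** *Let $\mathfrak g$ be any restricted Lie algebra and let $0\neq x\in\mathcal N_p(\mathfrak g)$.*

*(a) We have $x\in\mathcal V(\chi)$ if and only if there is $\lambda\in[x,\mathfrak g]^\perp$ such that*
$$\lambda(u)^p-\lambda(u^{[p]})=\chi(u)^p\quad(u\in\mathfrak c_x),\qquad \lambda(\beta_x(y))=\chi([x,y])^p\quad(y\in\mathfrak g).\tag{1}$$

*(b) The set $\Sigma_x$ is a closed connected additive subgroup of $\mathfrak g^*$ of dimension $\dim\mathfrak g^x$.*

*(c) We have $\Sigma_x=[x,\mathfrak g]^\perp$ if and only if $\beta_x(\mathfrak g)\subseteq[x,\mathfrak g]$.*

### Method

Our approach resembles the specialisation method of Premet and Stewart [PSt, §§3.3, 4.2]. They regard an adjoint operator as an endomorphism of a lattice over $k[t]$ or $\mathbb Z$. Specialising kernels gives inequalities between the general and the special fibre. The elementary divisors of the powers of the operator decide whether its Jordan type changes.

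We consider the Rees algebra of $U$, a $k[t]$-lattice with general fibre $U$ and special fibre $S$. Premet and Skryabin used semicontinuity in this family, which gives one direction of Theorem A. The new point is that if $x^{[p]}=0$, then every nonzero elementary divisor of every power of $\operatorname{ad}x$ on this lattice is a unit. We prove this in the form of an equivariant splitting of the PBW filtration (Theorem 3.2). It allows us to pass information in the direction opposite to semicontinuity.

Lemma 3.1 is an infinitesimal analogue of the periodicity theorem of Almkvist and Fossum [AF] for $\mathbb Z/p$. The quotient $\ker D/(\ker D\cap\operatorname{im}D)$ used in §6 is familiar from the semisimplification of tensor categories [EO]. No results of those two papers are needed.

## 2. Preliminaries

We use the following standard facts.

**(F1)** [SF] The map $\xi$ is $p$-semilinear. For a basis $y_1,\dots,y_n$ of $\mathfrak g$, the ring $Z_p$ is polynomial on the $\xi(y_i)$. The algebra $U$ is free over $Z_p$ on the monomials $y_1^{a_1}\cdots y_n^{a_n}$ with $0\le a_i<p$.

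**(F2)** (Friedlander–Parshall [FP, §6]; see also [P2].) The variety $\mathcal V(M)$ is a closed cone. Its dimension is the complexity of $M$, that is, the rate of growth of a minimal projective resolution. In particular, $M$ is projective if and only if $\mathcal V(M)=0$.

**(F3)** [SF, Chapter 2] A restricted Lie algebra $\mathfrak h$ over $k$ is a torus if and only if $\mathcal N_p(\mathfrak h)=0$.

Let $U_{\le d}$ be the PBW filtration, and let $\sigma(u)\in S$ be the principal symbol of $u\neq0$. We regard elements of $Z_p$ as polynomial functions on $\mathfrak g^*$ by setting $\xi(y)(\chi)=\chi(y)^p$. This identifies $Z_p$ with the ring of $p$-th powers in $S$. For $0\ne z\in Z_p$, the symbol $\sigma(z)$ is the top homogeneous component of the function $z$. Let $\mathfrak m_\chi\subset Z_p$ be the maximal ideal of $\chi$.

Put $\Lambda=k[D]/(D^p)$. This is a Hopf algebra with $D$ primitive, so the tensor product of a free $\Lambda$-module with any $\Lambda$-module is free. For a finite-dimensional $\Lambda$-module $M$, put
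$$H(M)=\ker D/\operatorname{im}D^{p-1}.$$
Its dimension is the number of Jordan blocks of size less than $p$. Thus $M$ is free if and only if $H(M)=0$, if and only if $D^{p-1}$ has rank $(\dim M)/p$.

For $x\in\mathcal N_p(\mathfrak g)$ we let $D=\operatorname{ad}x$ act by derivations on $\mathfrak g$, $S$, $U$ and $U_\chi$. These are all $\Lambda$-modules. In any associative $k$-algebra,
$$(\operatorname{ad}x)^{p-1}(a)=\sum_{i=0}^{p-1}x^iax^{p-1-i}.\tag{2}$$

## 3. An equivariant PBW theorem

**Lemma 3.1.** *Let $V$ be a $\Lambda$-module with basis $v_1,\dots,v_m$, where $Dv_i=v_{i+1}$ for $i<m$ and $Dv_m=0$. For every $d\ge p$ there is a free $\Lambda$-submodule $F_d$ such that*
$$S^d(V)=v_1^p\,S^{d-p}(V)\oplus F_d .$$

*Proof.* Since $D(v_1^p)=0$, the derivation $D$ acts on the graded ring $R=S(V)/(v_1^p)$. Free modules are projective, so it suffices to show that $R_d$ is free for $d\ge p$. We use induction on $m$. If $m=1$, then $R_d=0$.

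Let $m\ge2$. The element $v_m$ is killed by $D$ and is not a zero divisor in $R$. The quotient $R'=R/(v_m)$ is the ring attached to a Jordan block of size $m-1$. For $d\ge p$ the module $R'_{d+1}$ is free by induction, so the sequence of $\Lambda$-modules
$$0\longrightarrow R_d\xrightarrow{\ v_m\ }R_{d+1}\longrightarrow R'_{d+1}\longrightarrow0$$
splits. Hence multiplication by $v_m^{p-1}$ induces an injection $H(R_d)\to H(R_{d+p-1})$.

On the other hand, if $Df=0$ then
$$D^{p-1}(v_{m-1}^{p-1}f)=(p-1)!\,v_m^{p-1}f=-v_m^{p-1}f .$$
So this injection is the zero map. Therefore $H(R_d)=0$. ∎

**Theorem 3.2.** *Let $x\in\mathcal N_p(\mathfrak g)$ and $D=\operatorname{ad}x$. There is a linear bijection $\phi:S\to U$ that commutes with $D$ and satisfies $\sigma(\phi(f))=f$ for every nonzero homogeneous $f$.*

*Proof.* Write $\mathfrak g=V_1\oplus\dots\oplus V_q$ as a sum of Jordan blocks for $D$. Let $V$ be one of them, with basis as in Lemma 3.1. By induction on $d$ we construct $\Lambda$-linear maps $\phi_V:S^d(V)\to U_{\le d}$ whose composite with $U_{\le d}\to S^d(\mathfrak g)$ is the inclusion.

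For $d<p$, use symmetrisation:
$$\phi_V(w_1\cdots w_d)=\frac1{d!}\sum_{\pi\in\mathfrak S_d}w_{\pi(1)}\cdots w_{\pi(d)}.$$

For $d\ge p$, use the decomposition of Lemma 3.1. On the first summand put
$$\phi_V(v_1^pf)=\xi(v_1)\,\phi_V(f).$$
This has the right symbol, and it commutes with $D$ because $\xi(v_1)$ is central. On the projective module $F_d$, choose any $\Lambda$-linear lift of the inclusion $F_d\to S^d(\mathfrak g)$ along the surjection $U_{\le d}\to S^d(\mathfrak g)$.

Now $S=S(V_1)\otimes\dots\otimes S(V_q)$. Define
$$\phi(f_1\cdots f_q)=\phi_{V_1}(f_1)\cdots\phi_{V_q}(f_q),\qquad f_i\in S(V_i).$$
This commutes with $D$ by the Leibniz rule. It induces the identity on associated graded spaces, so it is bijective. ∎

**Corollary 3.3.** *If $0\ne u\in DU$, then $\sigma(u)$ vanishes on $[x,\mathfrak g]^\perp$.*

*Proof.* Write $u=D\phi(f)=\phi(Df)$. Then $\sigma(u)$ is the top homogeneous component of $Df$. Since $D$ preserves degrees in $S$, this component lies in $DS$. By the Leibniz rule, $DS$ lies in the ideal generated by $[x,\mathfrak g]$. ∎

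## 4. Support and central commutators

Fix $0\ne x\in\mathcal N_p(\mathfrak g)$. Since $D$ is $Z_p$-linear on $U$, the subspace
$$J_x=Z_p\cap DU$$
is an ideal of $Z_p$.

**Lemma 4.1.** *For $\chi\in\mathfrak g^*$ the following are equivalent:*

*(i) $x\notin\mathcal V(\chi)$;*

*(ii) $U_\chi$ is a free $\Lambda$-module under $D=\operatorname{ad}x$;*

*(iii) $z(\chi)\neq0$ for some $z\in J_x$.*

*In particular, $\Sigma_x$ is the zero set of $J_x$.*

*Proof.* Put $x'=x-\chi(x)\in U_\chi$.

(i)⇒(ii). The bimodule $U_\chi$ has a composition series with factors $L\otimes L'^{*}$, where $L$ and $L'$ are simple $U_\chi$-modules. Make $L$ and $L'$ into $\Lambda$-modules through $x'$. Then $D$ acts on each factor by the tensor product action. By (i), $L$ is free. So every factor is free, and hence so is $U_\chi$.

(ii)⇒(iii). Let $O$ be the localisation of $Z_p$ at $\mathfrak m_\chi$. Then $U_O=U\otimes_{Z_p}O$ is free of finite rank over $O$. Lift a $\Lambda$-basis of $U_\chi$ to elements $u_j\in U_O$. By Nakayama's lemma the elements $D^iu_j$, $0\le i<p$, form an $O$-basis of $U_O$. Hence $\ker D=\operatorname{im}D^{p-1}$ on $U_O$, and in particular $1\in DU_O$. Clearing denominators gives (iii).

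(iii)⇒(i). By (iii) there is $u\in U_\chi$ with $Du=1$. Then $D^{p-1}(u^{p-1})=(p-1)!=-1$. Let $v$ be a vector in a $U_\chi$-module with $x'v=0$. Applying (2) to $x'$ gives
$$-v=(x')^{p-1}u^{p-1}v.$$
So $\ker x'=\operatorname{im}(x')^{p-1}$ on every module, which is (i). ∎

**Proposition 4.2.** *If a nonzero polynomial $f\in k[\mathfrak g^*]$ vanishes on $\Sigma_x$, then its top homogeneous component $f^{\rm top}$ vanishes on $[x,\mathfrak g]^\perp$.*

*Proof.* Regard $f^p$ as an element of $Z_p$. By Lemma 4.1 and the Nullstellensatz, $f^{pN}\in J_x$ for some $N\ge1$. Its symbol is $(f^{\rm top})^{pN}$. Now apply Corollary 3.3. ∎

## 5. Proof of Theorem A

For a linear subspace $L\subseteq\mathfrak g$, put
$$X(L)=\{\chi:\mathcal V(\chi)\cap L\neq0\},\qquad X_0(L)=\{\chi:\mathcal N_p(\mathfrak g_\chi)\cap L\ne0\}.$$
Let $P_L$ be the projective variety of lines in the cone $\mathcal N_p(\mathfrak g)\cap L$. Then
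$$X(L)=\bigcup_{[x]\in P_L}\Sigma_x,\qquad X_0(L)=\bigcup_{[x]\in P_L}[x,\mathfrak g]^\perp .$$

Both sets are closed. Indeed, by Lemma 4.1, $\chi\in\Sigma_x$ means that $(\operatorname{ad}x)^{p-1}$ has rank less than $p^{n-1}$ on $U_\chi$. By (F1) this is a closed condition on $([x],\chi)$. So is the condition $\chi([x,\mathfrak g])=0$. Finally, the projection $P_L\times\mathfrak g^*\to\mathfrak g^*$ is a closed map.

**Proposition 5.1.** *$X(L)\neq\mathfrak g^*$ if and only if $X_0(L)\ne\mathfrak g^*$.*

*Proof.* Suppose $X(L)\ne\mathfrak g^*$. Choose $f\neq0$ vanishing on $X(L)$. By Proposition 4.2, the nonzero polynomial $f^{\rm top}$ vanishes on $[x,\mathfrak g]^\perp$ for every $[x]\in P_L$. Hence $X_0(L)\ne\mathfrak g^*$.

The converse is the deformation argument of [PSk], which we include for completeness. Let $\chi\notin X_0(L)$. Form the Rees algebra $\widetilde U=\bigoplus_d U_{\le d}\,t^d\subset U[t]$ and its quotient
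$$\widetilde U_\chi=\widetilde U/(t^p\xi(y)-\chi(y)^p:y\in\mathfrak g).$$
By the PBW theorem, $\widetilde U_\chi$ is free of rank $p^n$ over $k[t]$. It carries the $k[t]$-linear adjoint action of $\mathfrak g$. Its fibre at $t=c\neq0$ is $U_{\chi/c}$. Its fibre at $t=0$ is the commutative local ring
$$S_\chi=S/\big((y-\chi(y))^p:y\in\mathfrak g\big).$$

Let $[x]\in P_L$ and $D=\operatorname{ad}x$. Choose $y$ with $\chi([x,y])\ne0$, and put $w=y-\chi(y)\in S_\chi$. The element $\varepsilon=D^{p-1}(w^{p-1})$ is killed by $D$. It is congruent to $-[x,y]^{p-1}$ modulo $w$, so it is a unit. Every $f\in S_\chi$ with $Df=0$ therefore satisfies
$$f=D^{p-1}(w^{p-1}\varepsilon^{-1}f).$$
Thus $S_\chi$ is free over $\Lambda$.

Consider the set of $c\in k$ such that some $[x]\in P_L$ acts non-freely on the fibre at $c$. It is closed because $P_L$ is projective. We have shown that it omits $0$, so it is finite. For $c\neq0$ outside it, Lemma 4.1 gives $\chi/c\notin X(L)$. ∎

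**The first equality.** For $0\le r\le n$, a closed cone in $\mathfrak g$ has dimension at most $r$ if and only if it meets some linear subspace of codimension $r$ only in $0$. Therefore
$$\{\chi:\dim\mathcal V(\chi)\le r\}=\bigcup_{\operatorname{codim}L=r}\big(\mathfrak g^*\setminus X(L)\big).$$
The same formula holds with $\mathcal N_p(\mathfrak g_\chi)$ and $X_0(L)$ in place of $\mathcal V(\chi)$ and $X(L)$. By Proposition 5.1, one of these two open sets is nonempty exactly when the other is. So the two minima agree, and each is attained on a dense open set.

By (F2) and (F3), the case $r=0$ is the equivalence of conditions 1 and 2. This proves the Premet–Skryabin conjecture.

**The second equality.** Put $e=\dim_Q\Omega_{Q/Q_p}$. The ring $U$ is a domain that is finite over its centre $Z$, and $Z$ is finite over $Z_p$. So there is a dense open subset of $\operatorname{Spec}Z$ on which $U$ is Azumaya, $Z$ is regular, and $\Omega_{Z/Z_p}$ is locally free of rank $e$. For generic $\chi$ the whole fibre over $\chi$ lies in this subset.

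For such $\chi$, the algebra $U_\chi$ is Azumaya over the Artinian ring $Z/\mathfrak m_\chi Z$. Since $k$ is algebraically closed, the two are Morita equivalent.

Each local factor of $Z/\mathfrak m_\chi Z$ is a quotient of an $n$-dimensional regular local ring by $n$ elements. It is therefore an Artinian complete intersection. Its embedding dimension is the dimension of the fibre of $\Omega_{Z/Z_p}$, namely $e$. By Tate's theorem [T], the residue field of such a ring has Poincaré series
$$(1+t)^e/(1-t^2)^e=(1-t)^{-e}.$$
So every simple $U_\chi$-module has complexity $e$, and (F2) gives $\dim\mathcal V(\chi)=e$ for generic $\chi$.

Finally, the finite extension $Q/Q_p$ is separable if and only if $e=0$. ∎

## 6. Proof of Theorem C

Fix $0\ne x\in\mathcal N_p(\mathfrak g)$. Put $D=\operatorname{ad}x$ and $R=k[s]/(s^{p+1})$. We compute the ideal $J_x$ exactly.

**Lemma 6.1.** *For $y\in\mathfrak g$ we have $(x_y)^{[p]}=s^p\beta_x(y)$ in $\mathfrak g\otimes R$, and*
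$$\xi([x,y])-\beta_x(y)\in D^{p-1}U.$$
*In particular, $\beta_x(y)\in\mathfrak g^x$.*

*Proof.* The element $\gamma=\sum_{i<p}s^iy^i/i!$ is invertible in $U\otimes R$. Modulo $s^p$, the usual identity for conjugation by an exponential involves only the factorials $i!$ with $i<p$. Hence
$$\gamma x\gamma^{-1}=x_y+s^pa\qquad\text{for some }a\in U.$$
The element $x^p=\xi(x)$ is central. Taking $p$-th powers and using (2), we obtain
$$x^p=(x_y)^p+s^pD^{p-1}a .$$

The map $w\mapsto w^p-w^{[p]}$ is $p$-semilinear on $\mathfrak g\otimes R$, and $x_y\equiv x-s[x,y]$ modulo $s^2$. Therefore
$$(x_y)^p-(x_y)^{[p]}=x^p-s^p\xi([x,y]).$$
Combining the last two equations gives
$$(x_y)^{[p]}=s^p\big(\xi([x,y])-D^{p-1}a\big).$$
This proves the first two assertions. The last follows because $D$ kills $Z_p$ and $D^{p-1}U$. ∎

Put $\mathfrak n=\mathfrak g^x\cap[x,\mathfrak g]$. This is an ideal of $\mathfrak g^x$, not necessarily closed under the $p$-map. Let $\mathfrak l=\mathfrak g^x/\mathfrak n$, and write $u\mapsto\bar u$ for the quotient map.

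By definition, $\mathfrak c_x$ is the preimage of the centre of $\mathfrak l$. It is closed under the $p$-map, because
$$[u^{[p]},w]=(\operatorname{ad}u)^{p-1}[u,w]\in\mathfrak n\qquad(u\in\mathfrak c_x,\ w\in\mathfrak g^x).$$

Choose $u_1,\dots,u_l\in\mathfrak g^x$ lifting a basis of $\mathfrak l$. Choose a basis $a_1,\dots,a_r$ of a complement to $\mathfrak g^x+[x,\mathfrak g]$ in $\mathfrak g$. Together the $u_j$ and $a_i$ give a basis of $\mathfrak g/[x,\mathfrak g]$. So they restrict to coordinates on $[x,\mathfrak g]^\perp$, and $l+r=\dim\mathfrak g^x$.

Let $U^D$ be the kernel of $D$ on $U$. By the Leibniz rule, $U^D\cap DU$ is a two-sided ideal of $U^D$. Put
$$\overline U=U^D/(U^D\cap DU),\qquad B=U(\mathfrak l)[t_1,\dots,t_r].$$
The map $\mathfrak g^x\to\overline U$ kills $\mathfrak n$. Together with $t_i\mapsto\xi(a_i)$, it defines an algebra homomorphism $B\to\overline U$.

**Lemma 6.2.** *The homomorphism $B\to\overline U$ is injective.*

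*Proof.* The image of a nonzero element of $B$ is represented by a nontrivial linear combination $w$ of monomials
$$u_1^{b_1}\cdots u_l^{b_l}\,\xi(a_1)^{c_1}\cdots\xi(a_r)^{c_r}.$$
Its symbol is a nonzero polynomial in the $u_j$ and the $a_i^p$, so it does not vanish identically on $[x,\mathfrak g]^\perp$. By Corollary 3.3, $w\notin DU$. ∎

The natural map $\rho:Z_p\to\overline U$ has kernel $J_x$ and central image. By Lemma 6.1,
$$\rho(\xi(u))=\bar u^{\,p}-\overline{u^{[p]}}\ \ (u\in\mathfrak g^x),\qquad \rho(\xi([x,y]))=\overline{\beta_x(y)},\qquad \rho(\xi(a_i))=t_i.\tag{3}$$
These elements generate $\rho(Z_p)$, so $\rho(Z_p)\subseteq B$. Since $\overline{\beta_x(y)}$ is central in $B$, we have $\beta_x(y)\in\mathfrak c_x$.

By (F1) for $\mathfrak g^x$, the algebra $B$ is a finite $Z_p$-module. Its annihilator is $J_x$. So Lemma 4.1 and Nakayama's lemma give
$$\chi\in\Sigma_x\iff B/\mathfrak m_\chi B\neq0.\tag{4}$$

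**Proof of (a).** Suppose $\chi\in\Sigma_x$. Take a simple module over the nonzero finite-dimensional algebra $B/\mathfrak m_\chi B$. By Schur's lemma, $\mathfrak c_x$ acts on it by a linear form. This form vanishes on $\mathfrak n=\mathfrak c_x\cap[x,\mathfrak g]$, so it extends to some $\lambda\in[x,\mathfrak g]^\perp$. The equations (1) now follow from (3).

Conversely, suppose $\lambda\in[x,\mathfrak g]^\perp$ satisfies (1). We have
$$[\mathfrak c_x,\mathfrak g^x]\subseteq\mathfrak n\subseteq\mathfrak c_x\cap\ker\lambda.\tag{5}$$
By (5) and the first equation in (1), $\lambda$ defines a one-dimensional $U_\chi(\mathfrak c_x)$-module $k_\lambda$. The induced module
$$M=U_\chi(\mathfrak g^x)\otimes_{U_\chi(\mathfrak c_x)}k_\lambda$$
is nonzero by the PBW theorem. By (5), the vectors on which $\mathfrak c_x$ acts through $\lambda$ form a $\mathfrak g^x$-submodule. It contains $1\otimes1$, so it is all of $M$. In particular $\mathfrak n$ acts as zero.

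Make $M$ a $B$-module by letting $t_i$ act as $\chi(a_i)^p$. By (3) and the second equation in (1), $\rho(\xi(w))$ acts as $\chi(w)^p$ for $w\in\mathfrak g^x$, for $w\in[x,\mathfrak g]$, and for $w=a_i$. These elements span $\mathfrak g$, so $\mathfrak m_\chi M=0$. Now (4) gives $\chi\in\Sigma_x$.

**Proof of (b).** The algebra $B$ is a domain, so $J_x$ is prime. Hence $\Sigma_x$ is closed and irreducible. Since $B$ is finite over $Z_p/J_x$, the dimension of $\Sigma_x$ is the Gelfand–Kirillov dimension of $B$, which is $l+r=\dim\mathfrak g^x$. The equations (1) are additive in the pair $(\chi,\lambda)$, so $\Sigma_x$ is a subgroup.

**Proof of (c).** Suppose $\beta_x(\mathfrak g)\subseteq[x,\mathfrak g]$. The second equation in (1) gives $\Sigma_x\subseteq[x,\mathfrak g]^\perp$. Both sets are closed and irreducible of dimension $\dim\mathfrak g^x$, so they are equal.

Conversely, suppose they are equal. Then each $\xi([x,y])$ vanishes on $\Sigma_x$, so it lies in the prime ideal $J_x$. By (3), $\overline{\beta_x(y)}=0$, that is, $\beta_x(y)\in\mathfrak n\subseteq[x,\mathfrak g]$. ∎

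By (3), both equations in (1) are $p$-semilinear in $u$ and $y$ respectively. It therefore suffices to impose them on bases of $\mathfrak c_x$ and $\mathfrak g$.

## 7. Proof of Theorem B

Let $\mathfrak g=\operatorname{Lie}G$ with $G$ smooth and affine. Let $0\neq x\in\mathcal N_p(\mathfrak g)$ and $y\in\mathfrak g$. We show that $\beta_x(y)\in[x,\mathfrak g]$. Keep $R=k[s]/(s^{p+1})$, and put $\bar R=k[s]/(s^p)$.

The restricted enveloping algebra $U_0(\mathfrak g)$ is the Hopf algebra dual to the coordinate ring of the first Frobenius kernel $G_1$ [J, Part I, Chapters 7–9]. Thus $G_1(\bar R)$ is the group of group-like elements of $U_0(\mathfrak g)\otimes\bar R$. Such an element acts on $\mathfrak g\otimes\bar R$ through the adjoint $U_0(\mathfrak g)$-module structure.

Since $s^p=0$ in $\bar R$, the element
$$\bar g=\sum_{i<p}s^iy^i/i!$$
is group-like. So it is a point of $G(\bar R)$, and $\operatorname{Ad}(\bar g)x=x_y$ in $\mathfrak g\otimes\bar R$. Because $G$ is smooth, $\bar g$ lifts to a point $g\in G(R)$. Then
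$$\operatorname{Ad}(g)x=x_y+s^pw\qquad\text{for some }w\in\mathfrak g.$$

Embed $G$ as a closed subgroup of some $\mathrm{GL}_N$. Then $\operatorname{Ad}(g)$ is matrix conjugation, and the $p$-map on $\mathfrak g\otimes R$ is the matrix $p$-th power. By (2) and Lemma 6.1,
$$0=\operatorname{Ad}(g)\big(x^{[p]}\big)=(x_y+s^pw)^{[p]}=s^p\big(\beta_x(y)+(\operatorname{ad}x)^{p-1}w\big).$$
Hence $\beta_x(y)\in[x,\mathfrak g]$.

Theorem C(c) now gives $\Sigma_x=[x,\mathfrak g]^\perp$ for every nonzero $x\in\mathcal N_p(\mathfrak g)$. Equivalently, $\mathcal V(\chi)=\mathcal N_p(\mathfrak g_\chi)$ for every $\chi$.

Let $\mathfrak h$ be a restricted subalgebra. By definition, the support variety of the restriction of $M$ to $U_\chi(\mathfrak h)$ is $\mathcal V(M)\cap\mathfrak h$. By (F2), all these restrictions are projective if and only if
$$\mathcal V(\chi)\cap\mathfrak h=\mathcal N_p(\mathfrak g_\chi\cap\mathfrak h)=0.$$
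By (F3), this says that $\mathfrak g_\chi\cap\mathfrak h$ is a torus. The case $\mathfrak h=\mathfrak g$ is the semisimplicity criterion. ∎

## 8. Two examples

**The correction term is needed.** Let $\mathfrak g$ have basis $x,y,b,z$, with $b$ and $z$ central and
$$[x,y]=b,\qquad b^{[p]}=z,\qquad x^{[p]}=y^{[p]}=z^{[p]}=0.$$
Then $x_y=x-sb$, $\beta_x(y)=-z$ and $\mathfrak c_x=\langle x,b,z\rangle$. Theorem C gives
$$\Sigma_x=\{\chi:\chi(b)^p+\chi(z)=0\},\qquad\text{whereas}\qquad[x,\mathfrak g]^\perp=\{\chi:\chi(b)=0\}.$$
Neither set contains the other, so each inclusion in Theorem B fails for some $\chi$.

This can be checked directly. On a simple $U_\chi$-module, $b$ acts by a scalar whose $p$-th power is $\chi(b)^p+\chi(z)$. If the scalar is zero, the module is one-dimensional. If it is nonzero, the relation $[x,y]=b$ forces all Jordan blocks of $x$ to have size $p$.

**Witt algebras.** If $\operatorname{ad}x$ has no Jordan block of size one, then $\mathfrak g^x\subseteq[x,\mathfrak g]$. Lemma 6.1 and Theorem C(c) then give $\Sigma_x=[x,\mathfrak g]^\perp$.

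This applies to a partial derivative $x=\partial_i$ in the Jacobson–Witt algebra $W(m)$, where all blocks have size $p$. Hence $U_\chi(W(m))$ is not semisimple whenever $\chi$ is stabilised by some $\partial_i$. The linear form $\eta$ on $W(2)$ studied by Ma and Premet has this property [MP, Lemma 2.3]. So the non-semisimplicity of $U_\eta(W(2))$ follows without computing the centre.
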